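\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nc}{\mathsf{NC}}
\newcommand{\rnc}{\mathsf{RNC}}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{The Matching Problem in General Graphs is in Quasi-NC$^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic parallel algorithm for perfect matching in general graphs that takes time $O(\log^2 n)$ on $n^{O(\log n)}$ processors. The best previous bounds, due to Svensson and Tarnawski (2017), were $O(\log^3 n)$ and $n^{O(\log^2 n)}$. The improvement comes from isolating a perfect matching in $O(\log n)$ rounds instead of $O(\log^2 n)$. It also places the problem in space $O(\log^2 n)$.

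We further show that polynomially many processors suffice for one augmentation: a shortest augmenting path in a general graph can be found in $\nc^2$. One can therefore test in $\nc^2$ whether a given matching is maximum, and whether a graph has a unique perfect matching.
\end{abstract}

\section{Introduction}

Perfect matching is a standard test of whether parallel algorithms need randomness. Recall that $\nc^k$ consists of the problems with uniform circuits of polynomial size and depth $O(\log^k n)$, and that $\nc=\bigcup_k\nc^k$. Allowing random bits gives $\rnc$, and allowing quasi-polynomial size gives quasi-$\nc$. Deciding whether a perfect matching exists is in $\rnc$ by Lov\'asz~\cite{Lov79}, and finding one is in $\rnc$ by~\cite{KUW86,MVV87}.

The algorithm of Mulmuley, Vazirani and Vazirani~\cite{MVV87} uses randomness only to choose edge weights that are \emph{isolating}, meaning that exactly one perfect matching has minimum weight. Fenner, Gurjar and Thierauf~\cite{FGT16} constructed $n^{O(\log n)}$ weight functions, with values $n^{O(\log n)}$, such that every bipartite graph with a perfect matching is isolated by one of them. Svensson and Tarnawski~\cite{ST17} did the same for general graphs, with $n^{O(\log^2 n)}$ in place of $n^{O(\log n)}$. Their circuits have that size and depth $O(\log^3 n)$.

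Two special cases have since been settled. Planar perfect matching is in $\nc$~\cite{AV20,San18}. Very recently, Chatterjee, Ghosh, Gurjar, Raj and Thierauf~\cite{CGGRT26} proved that bipartite matching is in $\nc$; see also~\cite{KS26}. Their method extends to noncommutative rank, but the noncommutative rank of the Tutte matrix measures only fractional matchings~\cite{OS23}. For general graphs, maximum matching is now known to be in catalytic logspace~\cite{CDKMS26}. To our knowledge, however, the parallel bounds of~\cite{ST17} have not been improved.

Our main result gives general graphs the isolation bounds that~\cite{FGT16} obtained for bipartite graphs.

\begin{theorem}\label{thm:main}
For every $n$, one can generate in space $O(\log^2 n)$ a family of $n^{O(\log n)}$ weight functions on the pairs of $\{1,\dots,n\}$, with nonnegative integer values at most $n^{O(\log n)}$, such that the following holds. For every graph on these vertices and every nonempty face $F$ of its perfect matching polytope, all but a $1/n$ fraction of the functions have a unique minimizer among the perfect matchings in $F$.
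\end{theorem}

\begin{corollary}\label{cor:main}
In general graphs:
\begin{enumerate}
\item[(a)] A perfect matching, or a minimum-cost one for polynomially bounded integer costs, can be found (if one exists) by uniform circuits of depth $O(\log^2 n)$ and size $n^{O(\log n)}$, and in space $O(\log^2 n)$.
\item[(b)] The existence of a perfect matching can be decided in $\rnc^2$ with $O(\log^2 n)$ random bits.
\end{enumerate}
\end{corollary}

Directed reachability reduces to perfect matching~\cite{CSV84}. Lowering the depth or the space in (a) to $o(\log^2 n)$ would therefore improve on Savitch's theorem.

We do not bring the size down to a polynomial. Our second result does so for a single step of the classical matching algorithms.

\begin{theorem}\label{thm:aug}
The following problems on general graphs are in $\nc^2$.
\begin{enumerate}
\item[(a)] Given a matching, find a shortest augmenting path or report that the matching is maximum.
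\item[(b)] Decide whether the graph has exactly one perfect matching.
\end{enumerate}
\end{theorem}

In bipartite graphs, (a) is a directed shortest path problem, and (b) is in $\nc$ by~\cite{KVV85}; see also~\cite{HMT06}. As far as we know, neither was known to be in $\nc$ for general graphs.

\subsection{Isolation in rounds}

The constructions of~\cite{FGT16,ST17} pass through a decreasing sequence of faces of the perfect matching polytope. Each round lists polynomially many vectors and picks a weight function that is orthogonal to none of them. Minimizing this function gives a subface parallel to none of the listed vectors. A round costs a polynomial factor, both in the size of the weights and in the number of choices, so the exponent of the final bound is proportional to the number of rounds.

In a bipartite graph the listed vectors are short cycles. Each round doubles the girth of the support of the face, and $O(\log n)$ rounds leave one matching.

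\subsection{The challenge of nested odd sets}

A face in a general graph also has a laminar family of tight odd sets. The proof in~\cite{ST17} maintains that every such set of size at most $\lambda$ is \emph{contractible}: its boundary edge determines the matching inside it. The sets with size between $\lambda$ and $2\lambda$ form chains, which may be long. They are made contractible by treating one layer of a chain, then two consecutive layers, then four, and so on. This takes $\log n$ rounds for each of the $\log n$ values of $\lambda$.

One would like to treat a stretch of a chain as soon as it has few vertices, even when the sets bounding it are large. The difficulty is that every round can create new tight sets. These bound new stretches, which the round could not have listed and which need not be contractible.

\subsection{Our approach}

\paragraph{Shells.} Call the difference of two nested laminar sets a \emph{shell}. We do not require small shells to be contractible. We require only that the matchings of the face have at most $n^8$ different restrictions to each of them. This weaker condition survives the arrival of new tight sets. A new shell splits into an old shell and two ends, and each end is a union of siblings of the old family. Two rounds determine the matching on all three parts from their boundary edges, and there are at most four such edges. So the exponent $8$ does not grow, and two rounds suffice to double $\lambda$.

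\paragraph{One graph for all scales.} To handle unions of siblings we use a multigraph whose nodes are the laminar sets. Each edge joins the two largest sets that it leaves, and its length is half their total size. The girth condition becomes a lower bound on the shortest vector of a lattice, as in the formulation of Gurjar, Thierauf and Vishnoi~\cite{GTV21}. The use of laminar families, of set sizes as lengths, and of lifting through contractible sets all come from~\cite{ST17}. What is new is the invariant on shells.

\paragraph{Augmenting paths.} Shells also drive Theorem~\ref{thm:aug}. Shortest paths are usually computed in parallel by doubling. This fails for alternating paths, because two shortest subpaths may intersect. We cut a shortest alternating path along a tree built from an optimal dual solution and Kotzig's theorem on bridges. Each shell of this tree yields a problem with at most four terminals, and \emph{every} optimal solution of that problem stays inside the shell. Solutions for disjoint shells can thus be combined freely. The algorithm tabulates all problems with four terminals and never computes the tree.

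\subsection{Future work}

Whether perfect matching in general graphs is in $\nc$ remains open. Theorem~\ref{thm:aug} handles nested blossoms along one path, while~\cite{CGGRT26} handles many paths when there are no blossoms. We do not know how to combine the two. It would also be interesting to extend Theorem~\ref{thm:main} to linear matroid parity.

\subsection{Outline}

Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:sibling} introduces the sibling graph. Section~\ref{sec:good} defines the invariant and derives Theorem~\ref{thm:main} from a doubling step, which is proved in Section~\ref{sec:key}. Section~\ref{sec:aug} proves Theorem~\ref{thm:aug} and is independent of Sections~\ref{sec:sibling}--\ref{sec:key}.

\section{Preliminaries}\label{sec:prelim}

Let $G=(V,E)$ be a simple graph with $n$ vertices and $m$ edges. We assume that $n$ is even and at least $16$; smaller graphs can be padded with disjoint edges. Put $k=\lceil\log_2 n\rceil$. For $U\subseteq V$, let $E(U)$ be the set of edges with both ends in $U$, and let $\delta(U)$ be the set of edges with exactly one. Edges of $\delta(U)$ \emph{cross} $U$. We write $\one_A$ for the indicator vector of $A\subseteq E$, and $y(A)=\sum_{e\in A}y_e$. No constants have been optimized.

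\subsection{Parallel complexity}\label{sec:complexity}

Circuits have bounded fan-in. They are uniform if they can be generated in space logarithmic in their size. We derive Corollary~\ref{cor:main}(a) from Theorem~\ref{thm:main} as in~\cite{FGT16,ST17}.

Give the Tutte matrix the entries $\pm2^{w(e)}$. If $w$ isolates a matching $M$, the determinant is $2^{2w(M)}$ times an odd number. Moreover, $e\in M$ exactly when deleting $e$ makes the determinant divisible by $2^{2w(M)+1}$~\cite{MVV87}.

These determinants have $b=n^{O(\log n)}$ bits. We compute them modulo $O(b)$ primes of $O(\log b)$ bits each, in depth $O(\log^2 n)$~\cite{Ber84}. Reduction modulo the primes and Chinese remaindering have uniform circuits of size $b^{O(1)}$ and depth $O(\log b)$~\cite{HAB02}. We do this for all weight functions in parallel and output one result that is a perfect matching.

Given costs $c$, which we may assume nonnegative, we use the weights $Kc+w$ with $K>w(E)$ and output the cheapest matching found. This is correct by Theorem~\ref{thm:main} applied to the face of minimum-cost matchings. Evaluating the circuits depth-first gives the space bound~\cite{Bor77}.

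\subsection{Perfect matching polytope}

By Edmonds' theorem~\cite{Edm65}, the convex hull of the perfect matchings is
\[
\{x\ge0:\ x(\delta(v))=1\text{ for }v\in V,\quad x(\delta(S))\ge1\text{ for }|S|\text{ odd}\}.
\]
A \emph{face} always means a nonempty face of this polytope, and $M\in F$ means that $M$ is a perfect matching in $F$. Let $E(F)$ be the union of these matchings, and let $\lin(F)$ be the linear span of their differences. Let $F[w]$ be the subface of $F$ that minimizes $w$.

An odd set is \emph{tight} for $F$ if every $M\in F$ crosses it exactly once. A family is \emph{laminar} if any two members are nested or disjoint. We call $(F,\cL)$ a \emph{pair} if $\cL$ is a maximal laminar family of sets tight for $F$. Then $\cL$ contains all singletons. Sets tight for $F$ are tight for its subfaces, so $\cL$ extends to a pair for any subface.

The affine hull of a face is given by its tight constraints. By uncrossing, on the coordinates $E(F)$ the cuts of $\cL$ span all tight cuts~\cite[Lemma~2.2]{ST17}. This gives the following description.

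\begin{fact}\label{fact:lin}
If $(F,\cL)$ is a pair, then
$\lin(F)=\{y:\ \supp y\subseteq E(F),\ y(\delta(S))=0\text{ for all }S\in\cL\}$.
\end{fact}

\begin{fact}\label{fact:swap}
\emph{(a)} If $y\in\lin(F[w])$, then $\langle w,y\rangle=0$.
\emph{(b)} If $M,M'\in F$ agree on $\delta(U)$, then the restriction of $\one_M-\one_{M'}$ to $E(U)$ lies in $\lin(F)$.
\end{fact}

\begin{proof}
All matchings of $F[w]$ have the same weight, which gives (a). For (b), exchange the parts of $M$ and $M'$ inside $U$. The two resulting perfect matchings have the same midpoint as $M$ and $M'$. Since $F$ is a face, both lie in $F$.
\end{proof}

\subsection{Weight functions}

Number the pairs of vertices $e_1,e_2,\dots$. Let $q=2^{100k}\ge n^{100}$, and let $p\le2q$ be the least prime above $q$. Let $\cW$ consist of the $q$ functions
\[
e_j\mapsto a^j\bmod p,\qquad a=1,\dots,q.
\]

\begin{lemma}\label{lem:hash}
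Let $\cY$ be a set of at most $n^{90}$ nonzero vectors in $\mathbb Z^E$ with entries in $[-2n,2n]$. With probability at least $1-n^{-8}$, a uniformly random $w\in\cW$ satisfies $\langle w,y\rangle\ne0$ for all $y\in\cY$.
\end{lemma}

\begin{proof}
Modulo $p$, each $\langle w,y\rangle$ is a nonzero polynomial in $a$ of degree at most $n^2$. So at most $n^{92}$ values of $a$ fail.
\end{proof}

The \emph{concatenation} of $w_1,\dots,w_r\in\cW$ is $w=\sum_i(np)^{r-i}w_i$. Each $w_i$ gives every matching a weight less than $np$. Hence $F[w]=F[w_1][w_2]\cdots[w_r]$.

\section{The sibling graph and balanced vectors}\label{sec:sibling}

Let $(F,\cL)$ be a pair, and put $\cL^+=\cL\cup\{V\}$. The \emph{children} of $T\in\cL^+$ are the maximal members of $\cL$ properly contained in $T$. They partition $T$ unless $T$ is a singleton. An edge \emph{belongs to} the smallest $T\in\cL^+$ that contains both its ends.

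\begin{definition}
The \emph{sibling graph} $H$ of $(F,\cL)$ is a multigraph with node set $\cL$ and edge set $E(F)$. An edge $e$ belonging to $T$ joins the two children $S,S'$ of $T$ that contain its ends. Its \emph{span} is $U_e=S\cup S'$ and its \emph{length} is $\ell(e)=|U_e|/2$.

A vector $\chi\in\mathbb Z^{E(F)}$ is \emph{balanced} if its entries sum to zero around every node of $H$. Its \emph{norm} is $\|\chi\|=\sum_e\ell(e)|\chi_e|$.
\end{definition}

We use three immediate properties.
\begin{enumerate}
\item[(P1)] If $e\in M\in F$, then $M\cap E(U_e)$ is a perfect matching of $U_e$. Indeed, $e$ is the only edge of $M$ that crosses $S$ or $S'$.
\item[(P2)] The restriction of a balanced vector to the edges belonging to one set $T$ is balanced.
\item[(P3)] If a balanced $\chi$ is nonzero on an edge at the node $S$, then $|S|\le\|\chi\|$. Indeed, the entries at $S$ have absolute values summing to at least $2$, and each edge at $S$ has length at least $|S|/2$.
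\end{enumerate}

The next lemma is the signature argument of~\cite{FGT16} and~\cite[Lemma~5.4]{ST17}, stated for vectors.

\begin{lemma}\label{lem:count}
If every nonzero balanced vector has norm greater than $\lambda$, then at most $n^9$ balanced vectors have norm at most $2\lambda$.
\end{lemma}

\begin{proof}
Let $\chi\ne0$ be balanced with $\|\chi\|\le2\lambda$. Take $|\chi_e|$ copies of each edge $e$, all with the sign of $\chi_e$. At each node, pair the positive copies with the negative ones. This splits the copies into closed walks with alternating signs. The signed vector of each walk is balanced and nonzero, so each walk has length greater than $\lambda$. The lengths add up to $\|\chi\|$, so there is only one walk.

Lay this walk around a circle of circumference $\|\chi\|$, with each copy occupying a half-open arc of its own length. Mark the copies that cover four equally spaced points. The \emph{signature} of $\chi$ is the sequence of marked edges, each with its direction and sign. Between consecutive marks lies a segment, possibly empty, of length at most $\lambda/2$.

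The signature determines the sum of a segment's signed vector around every node. If the preceding mark has sign $s$ and ends at $A$, and the next mark has sign $s'$ and starts at $A'$, then these sums form the vector $-s\one_A-s'\one_{A'}$.

Suppose two vectors have the same signature. The difference of any two corresponding segments is then balanced and has norm at most $\lambda$, so it is zero. Hence the two vectors are equal. Counting signatures and the zero vector gives at most $(4m+1)^4\le16n^8\le n^9$ vectors.
\end{proof}

\section{Rigid sets and $\lambda$-goodness}\label{sec:good}

The \emph{trace} of a matching on $U\subseteq V$ is the set of its edges with at least one end in $U$. Let $\tau_F(U)$ be the number of different traces on $U$ of matchings in $F$. Clearly
\begin{equation}\label{eq:submult}
\tau_F(U\cup U')\le\tau_F(U)\,\tau_F(U').
\end{equation}
The set $U$ is \emph{rigid in $F$} if any two matchings of $F$ that agree on $\delta(U)$ have the same trace on $U$. For tight sets this is the contractibility of~\cite{ST17}. Singletons are rigid, and rigidity passes to subfaces.

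\begin{definition}
Let $(F,\cL)$ be a pair. A \emph{shell} is a set $T\setminus S$ with $T\in\cL^+$, $S\in\cL^+\cup\{\emptyset\}$ and $S\subseteq T$. A \emph{block of $T$} is a union of some of the children of $T$.
\end{definition}

An edge that crosses the shell $T\setminus S$ crosses $T$ or $S$. So the matchings of $F$ meet the boundary of a shell in at most $m^2\le n^4$ different ways.

\begin{definition}\label{def:good}
A pair $(F,\cL)$ is \emph{$\lambda$-good} if
\begin{enumerate}
\item[(i)] every nonzero balanced vector of its sibling graph has norm greater than $\lambda$, and
\item[(ii)] $\tau_F(U)\le n^8$ for every shell $U$ with $|U|\le\lambda$.
\end{enumerate}
\end{definition}

Every pair is $1$-good: a nonzero balanced vector has norm at least $2$, and a single vertex has at most $m$ traces. The next lemma connects condition (i) with rigidity.

\begin{lemma}\label{lem:block}
Let $D$ be a block of $T$, and let $M,M'\in F$ agree on $\delta(D)$. Let $\chi$ be the restriction of $\one_M-\one_{M'}$ to the edges of $E(D)$ that belong to $T$. Then $\chi$ is balanced and $\|\chi\|\le|D|$. If the children that form $D$ are rigid, then $M'$ and $\chi$ determine the trace of $M$ on $D$.
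\end{lemma}

\begin{proof}
Let $S\subseteq D$ be a child of $T$. Each of $M,M'$ crosses $S$ once. If one of these two edges crosses $D$, they coincide. Otherwise both lie in $E(D)$ and belong to $T$. In either case $\chi$ sums to zero around $S$.

The edges of $M$ in $E(D)$ that belong to $T$ have disjoint spans inside $D$, so their total length is at most $|D|/2$. The same holds for $M'$, which gives the norm bound. Finally, $M'$ and $\chi$ determine the edge of $M$ crossing each child $S\subseteq D$. By rigidity, this edge determines the trace on $S$.
\end{proof}

\begin{corollary}\label{cor:rigid}
If condition (i) holds for $\lambda$, then every block and every member of $\cL^+$ of size at most $\lambda$ is rigid. In particular, if $\lambda\ge n$, then $F$ is a single matching.
\end{corollary}

\begin{proof}
We treat the blocks of $T$ by induction on $|T|$. Let $D$ be a block of $T$ with $|D|\le\lambda$. Each child forming $D$ is a singleton or the union of its own children, so it is rigid by induction. Condition (i) forces $\chi=0$ in Lemma~\ref{lem:block}, so $D$ is rigid. For the last claim, note that $\delta(V)$ is empty.
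\end{proof}

The following doubling step is proved in Section~\ref{sec:key}. The corresponding step in~\cite{ST17} uses $\log_2 n+1$ weight functions.

\begin{theorem}\label{thm:key}
Let $(F,\cL)$ be $\lambda$-good, where $1\le\lambda<n$. Choose $w_1,w_2\in\cW$ independently and uniformly, and put $F'=F[w_1][w_2]$. With probability at least $1-2n^{-8}$, every pair $(F',\cL')$ with $\cL'\supseteq\cL$ is $2\lambda$-good.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take all concatenations of $2k$ functions from $\cW$. There are $q^{2k}=n^{O(\log n)}$ of them, and their values are below $(np)^{2k}=n^{O(\log n)}$. They depend only on $n$ and can be generated in space $O(\log^2 n)$.

Start from any pair $(F,\cL)$ and apply Theorem~\ref{thm:key} for $\lambda=1,2,\dots,2^{k-1}$. With probability at least $1-2kn^{-8}\ge1-1/n$, the final pair is $2^k$-good. Its face is then a single matching by Corollary~\ref{cor:rigid}.
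\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}(b)]
We use a substitution from~\cite{FGT16}. Choose $w_1,\dots,w_{2k}\in\cW$ at random, and put $x_e=\prod_i r_i^{w_i(e)}$ in the Tutte matrix. Suppose that the concatenation is isolating. Then exactly one perfect matching has the lexicographically least vector $(w_i(M))_i$. So the Pfaffian is a nonzero polynomial in $r_1,\dots,r_{2k}$, of degree $n^{O(1)}$.

By the Schwartz--Zippel lemma, it stays nonzero with probability at least $1-1/n$ when each $r_i$ is a random integer of $O(\log n)$ bits. The entries then have polynomially many bits, so the determinant can be computed in $\nc^2$. It vanishes whenever $G$ has no perfect matching. In total we use $O(k\log n)$ random bits.
\end{proof}

\section{Proof of Theorem~\ref{thm:key}: doubling $\lambda$ in two rounds}\label{sec:key}

Fix a $\lambda$-good pair $(F,\cL)$ with sibling graph $H$. Children, blocks, shells and spans refer to $\cL$ unless we call them \emph{new}, in which case they refer to $\cL'$.

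\subsection{Counting the traces on a shell}

\begin{lemma}\label{lem:shell}
Every shell $U$ with $|U|\le2\lambda$ satisfies $\tau_F(U)\le n^{43}$.
\end{lemma}

\begin{proof}
We use~\eqref{eq:submult} and condition (ii) throughout, and treat three cases of increasing generality.

\emph{Case 1: $U$ is also a block, formed by children of size at most $\lambda$.} These children are rigid by Corollary~\ref{cor:rigid}. There are at most $n^4$ choices for $M\cap\delta(U)$. Fix one matching $M'$ for each choice. By Lemma~\ref{lem:block}, the trace of $M$ is determined by $M'$ and a balanced vector of norm at most $2\lambda$. Lemma~\ref{lem:count} gives $\tau_F(U)\le n^{13}$.

\emph{Case 2: $U\in\cL^+$.} We may assume $|U|>\lambda$. Let $Q\subseteq U$ be a minimal member of $\cL^+$ of size greater than $\lambda$. Case~1 applies to $Q$, and $U\setminus Q$ is a shell of size less than $\lambda$. So $\tau_F(U)\le n^{21}$.

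\emph{Case 3: $U=T\setminus S$ with $S\ne\emptyset$.} Again assume $|U|>\lambda$. Let $T_1$ be the smallest member of $\cL^+$ that contains $S$ and has $|T_1\setminus S|>\lambda$. Let $S_1$ be its child containing $S$. Then
\[
U=(T\setminus T_1)\ \cup\ D\ \cup\ (S_1\setminus S),\qquad\text{where }D=T_1\setminus S_1.
\]
The first and last sets are shells of size at most $\lambda$, and together they contribute a factor $n^{16}$.

If Case~1 applies to $D$, we are done. Otherwise $D$ contains a child $Q$ of $T_1$ with $|Q|>\lambda$. The block $D\setminus Q$ has size less than $\lambda$, so it is rigid. Every edge crossing it also crosses $T_1$, $S_1$ or $Q$, so $\tau_F(D\setminus Q)\le m^3\le n^6$. Case~2 applies to $Q$, and we get $\tau_F(D)\le n^{27}$.
\end{proof}

\subsection{The two weight functions}

\paragraph{The choice of $w_1$.} Consider a shell $U$ of size at most $2\lambda$ and two different traces on $U$ that agree on $\delta(U)$. Let $\cY_1$ consist of the differences of all such traces. There are at most $4n^2\le n^3$ shells, so $|\cY_1|\le n^{89}$ by Lemma~\ref{lem:shell}.

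By Lemma~\ref{lem:hash}, with probability at least $1-n^{-8}$ the function $w_1$ is orthogonal to no vector of $\cY_1$. Assume this, and put $F_1=F[w_1]$. By Fact~\ref{fact:swap},
\begin{equation}\label{eq:shellsrigid}
\text{every shell of size at most $2\lambda$ is rigid in $F_1$.}
\end{equation}

\paragraph{The choice of $w_2$.} Call $e\in E(F_1)$ \emph{short} if both of its nodes in $H$ have size at most $2\lambda$. These nodes are shells, so they are rigid in $F_1$. Hence $M\cap E(U_e)$ is the same for all $M\in F_1$ that contain $e$. Write $\hat e$ for its indicator vector. For $\chi$ supported on short edges, define the \emph{lift}
\[
\Lambda\chi=\sum_e\chi_e\,\hat e .
\]
Let $\cY_2$ consist of the lifts of all nonzero balanced $\chi$ with $\|\chi\|\le2\lambda$ that are supported on short edges belonging to a single set $T$.

Such a lift agrees with $\chi$ on the edges belonging to $T$, so it is nonzero. Its $\ell_1$-norm is at most $\|\chi\|\le2n$, since $\hat e$ has $\ell(e)$ edges. Also $|\cY_2|\le n^9$ by Lemma~\ref{lem:count}. The set $\cY_2$ does not depend on $w_2$. So with probability at least $1-n^{-8}$, the function $w_2$ is orthogonal to no vector of $\cY_2$. Assume this as well. Then $F'=F_1[w_2]$ satisfies
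\begin{equation}\label{eq:nolift}
\cY_2\cap\lin(F')=\emptyset .
\end{equation}

\begin{lemma}\label{lem:blocksrigid}
Every block $D$ with $|D|\le2\lambda$ is rigid in $F'$.
\end{lemma}

\begin{proof}
Let $D$ be a block of $T$, let $M,M'\in F'$ agree on $\delta(D)$, and let $\chi$ be as in Lemma~\ref{lem:block}. It is balanced, has norm at most $2\lambda$, and is supported on short edges. Let $y$ be the restriction of $\one_M-\one_{M'}$ to $E(D)$. By Fact~\ref{fact:swap}, $y\in\lin(F')$.

The set $M\cap E(D)$ is a disjoint union of parts of two kinds. Each edge $e\in M\cap E(D)$ belonging to $T$ gives a part $M\cap E(U_e)$. Each child $S\subseteq D$ whose crossing edge leaves $D$ gives a part $M\cap E(S)$. By~\eqref{eq:shellsrigid}, the parts of the second kind are the same for $M$ and $M'$. Hence $y=\Lambda\chi$. Now~\eqref{eq:nolift} forces $\chi=0$, so $y=0$.
\end{proof}

\subsection{Extending the laminar family}

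Let $(F',\cL')$ be a pair with $\cL'\supseteq\cL$. We write $H'$, $U'_e$ and $\ell'$ for its sibling graph, spans and lengths.

\begin{lemma}\label{lem:refine}
Let $T'\in\cL'^+$ be a non-singleton, and let $T$ be the smallest member of $\cL^+$ containing $T'$.
\begin{enumerate}
\item[(a)] $T'$ and all of its new children are blocks of $T$.
\item[(b)] If $S'\in\cL'$, $S'\subsetneq T'$, and no member of $\cL$ lies strictly between $S'$ and $T'$, then $T'\setminus S'$ is a block of $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a child of $T$ that meets $T'$. By the choice of $T$, the set $S$ does not contain $T'$. By laminarity, $S\subsetneq T'$, so $S$ lies in a new child of $T'$. This proves (a). If $S$ also meets $S'$, then $S\subseteq S'$, since $S'\subsetneq S\subsetneq T'$ is excluded. So $S'$ is a block of $T$, which proves (b).
\end{proof}

We now verify both conditions of Definition~\ref{def:good} for $(F',\cL')$ and $2\lambda$.

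\paragraph{Condition (i).} Suppose that $\chi'\ne0$ is balanced in $H'$ and has norm at most $2\lambda$ there. By (P2), we may assume that its support belongs to a single $T'\in\cL'^+$. Let $T$ be as in Lemma~\ref{lem:refine}. For each $e\in\supp\chi'$, choose $M_e\in F'$ containing $e$, and put
\[
y=\sum_e\chi'_e\,\one_{M_e\cap E(U'_e)} .
\]
This vector agrees with $\chi'$ on the edges between new children of $T'$, so $y\ne0$. We show that $y\in\lin(F')\cap\cY_2$, which contradicts~\eqref{eq:nolift}.

To see that $y\in\lin(F')$, we use Fact~\ref{fact:lin}. The support of $y$ lies in $E(F')\cap E(T')$. Let $Q\in\cL'$. If $Q$ contains $T'$ or is disjoint from it, then $y(\delta(Q))=0$. Otherwise $Q$ lies in a new child $S'$ of $T'$. By (P1), the matching $M_e\cap E(U'_e)$ crosses $Q$ exactly once if $e$ is incident to $S'$ in $H'$, and not at all otherwise. So $y(\delta(Q))$ is the sum of $\chi'$ around $S'$, which is zero.

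To see that $y\in\cY_2$, let $P_e$ be the set of edges of $M_e\cap E(U'_e)$ that belong to $T$ in $H$. The set $U'_e$ is a block of $T$, and $M_e$ does not cross it. So the spans $U_f$ with $f\in P_e$ partition $U'_e$. By (P3) for $H'$, the two new children forming $U'_e$ have size at most $2\lambda$, so every $f\in P_e$ is short. Therefore
\[
\one_{M_e\cap E(U'_e)}=\sum_{f\in P_e}\hat f
\qquad\text{and}\qquad
\ell'(e)=\sum_{f\in P_e}\ell(f).
\]
Put $\chi=\sum_e\chi'_e\one_{P_e}$. Then $y=\Lambda\chi$, so $\chi\ne0$, and $\|\chi\|\le2\lambda$. The sum of $\chi$ around a child $S\subseteq T'$ of $T$ equals the sum of $\chi'$ around the new child containing $S$. No other node of $H$ is touched. So $\chi$ is balanced, and $y\in\cY_2$.

\paragraph{Condition (ii).} Let $U=T'\setminus S'$ be a nonempty new shell of size at most $2\lambda$. If $S'=\emptyset$, then $U$ is rigid in $F'$ by condition (i) and Corollary~\ref{cor:rigid}. If $S'\ne\emptyset$ and no $Q\in\cL^+$ satisfies $S'\subseteq Q\subseteq T'$, then $U$ is rigid in $F'$ by Lemmas~\ref{lem:refine}(b) and~\ref{lem:blocksrigid}. In both cases $\tau_{F'}(U)\le n^4$.

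In the remaining case, the sets $Q\in\cL^+$ with $S'\subseteq Q\subseteq T'$ form a nonempty chain. Let $Q_1$ be the smallest and $Q_2$ the largest. Then
\[
U=(Q_1\setminus S')\ \cup\ (Q_2\setminus Q_1)\ \cup\ (T'\setminus Q_2).
\]
The middle part is rigid in $F'$ by~\eqref{eq:shellsrigid}. Each of the other two is empty or a block, by Lemma~\ref{lem:refine}(b), and so is rigid in $F'$ by Lemma~\ref{lem:blocksrigid}. Thus the trace of $M\in F'$ on $U$ is determined by its edges crossing $S'$, $Q_1$, $Q_2$ and $T'$. There is at most one edge for each of these sets, so $\tau_{F'}(U)\le m^4\le n^8$.

This completes the proof of Theorem~\ref{thm:key}. \qed

\section{Proof of Theorem~\ref{thm:aug}: augmenting paths in $\nc^2$}\label{sec:aug}

In this section $M$ is a fixed perfect matching of $G$. For $Y\subseteq V$, a \emph{$Y$-matching} is a perfect matching $N$ of $G-Y$. Its \emph{cost} is $|N\setminus M|$, and it is \emph{optimal} if no $Y$-matching costs less.

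\begin{theorem}\label{thm:path}
Given $G$, $M$ and two vertices $a\ne b$, one can in $\nc^2$ find an optimal $\{a,b\}$-matching or report that none exists.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:aug}]
(a) Let $M_0$ be the given matching. For each pair $s,t$ of exposed vertices, delete the other exposed vertices and add new pendant edges $as$ and $bt$. Apply Theorem~\ref{thm:path} with $M=M_0\cup\{as,bt\}$. An $\{a,b\}$-matching exists exactly when there is an augmenting path from $s$ to $t$. An optimal one differs from $M_0$ in a shortest such path. Take the best pair.

(b) Set all variables of the Tutte matrix to $1$. Let $M$ be the set of edges $uv$ for which deleting the rows and columns $u,v$ leaves a nonsingular matrix. If $G$ has a unique perfect matching, it is $M$, as observed in~\cite{RV89}. So reject unless $M$ is a perfect matching. Otherwise, $M$ is unique exactly when no edge $uv\notin M$ admits a $\{u,v\}$-matching.
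\end{proof}

\subsection{The algorithm}

Call $N\setminus M$ the \emph{patch} of the $Y$-matching $N$. A set $A\subseteq E\setminus M$ is such a patch exactly when $A$, together with the edges of $M$ that touch neither $Y$ nor $A$, is a $Y$-matching. This can be checked in $\nc^1$, and it recovers $N$.

The algorithm keeps a table with an entry $A_Y$ for each $Y$ of size at most $4$. All entries are initially undefined. It performs the following round $2k+1$ times.

\begin{quote}
Form all unions of at most $13$ sets, each of which is a defined entry or a single edge of $E\setminus M$. Include the empty union. For each $Y$, if some of these unions are patches of $Y$-matchings, store a smallest one as $A_Y$.
\end{quote}

A round has polynomial size and depth $O(\log n)$, so the algorithm is in $\nc^2$. Entries are always valid patches and never get larger.

It remains to show that $A_{\{a,b\}}$ becomes optimal whenever an $\{a,b\}$-matching exists. Let $d$ be the optimal cost. If $d=0$, the first round finds the empty patch, so assume $d\ge1$. Everything below is used only in the analysis.

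\subsection{Conforming matchings}

Give the edges of $M$ cost $c(e)=0$ and the other edges cost $c(e)=1$. Add a new edge $g=ab$ of cost $-d$, possibly parallel to an existing edge. The minimum-cost perfect matchings of $G+g$ are $M$ and the optimal $\{a,b\}$-matchings extended by $g$. Let $F$ be their face, and put $E^*=E(F)$.

We use the laminar form of Edmonds' duality theorem~\cite{Edm65},~\cite[Chapters~25--26]{Sch03}. For any real edge costs $c'$, there are numbers $y_v$ for $v\in V$, a laminar family $\cB_0$ of odd sets of size at least $3$, and numbers $y_B>0$ for $B\in\cB_0$, such that
\[
y_u+y_v+\sum_{B\in\cB_0:\ uv\in\delta(B)}y_B\ \le\ c'(uv)\qquad\text{for every edge }uv,
\]
and $\sum_vy_v+\sum_By_B$ is the minimum $c'$-cost of a perfect matching.

Let $c'$ equal $c$ on $E^*$ and $c-1/n$ elsewhere. The optimal face for $c'$ is still $F$. By complementary slackness, every $B\in\cB_0$ is tight for $F$. With $c$ on the right-hand side, the inequality is an equality on $E^*$ and is strict elsewhere.

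Replace each set of $\cB_0$ that contains $a$ by its complement. This preserves the cuts and laminarity. We add up the values of equal sets and move the values of singletons into the $y_v$. Now all sets lie in $T_0=V\setminus\{a\}$. Let $\cB$ consist of $\cB_0$, $T_0$ and the singletons of $T_0$. No member of $\cB$ contains both ends of $g$.

A matching \emph{conforms} if it lies in $E^*$ and crosses each member of $\cB$ at most once. All matchings in $F$ conform. For $T\in\cB$, let $m_T$ be the edge of $M$ that crosses $T$. If $T$ is not a singleton, its \emph{base child} is its child in $\cB$ containing an end of $m_T$. The other children are matched in pairs by $M$. Let $K_T$ be the multigraph whose nodes are these other children and whose edges are the edges of $E^*$ between them.

\begin{lemma}\label{lem:conform}
\begin{enumerate}
\item[(a)] If some $Y$-matching conforms, then the optimal $Y$-matchings are exactly the conforming ones. All of them cross any given $B\in\cB$ equally often.
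\item[(b)] If $Y\subseteq T\in\cB$, then every conforming $Y$-matching contains $m_T$.
\item[(c)] The graph $K_T$ has exactly one perfect matching.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Every $Y$-matching $N$ satisfies
\[
c(N)\ \ge\ \sum_{v\notin Y}y_v+\sum_{B\in\cB_0}y_B\,|N\cap\delta(B)|\ \ge\ \sum_{v\notin Y}y_v+\sum_{B\in\cB_0:\ |B\setminus Y|\text{ odd}}y_B ,
\]
because $|N\cap\delta(B)|$ has the parity of $|B\setminus Y|$. Both inequalities are equalities exactly when $N$ conforms. The same parity gives the second claim. Taking $Y=\emptyset$ shows that $M$ is the only conforming perfect matching of $G$.

For the other two parts, fix for each $e\in E^*$ a matching $N_e\in F$ containing $e$.

(b) Let $N$ be a conforming $Y$-matching. Since $|Y|$ is even, $N$ crosses $T$ in exactly one edge $e$. Replace $N\cap E(T)$ by $N_e\cap E(T)$. The result is a perfect matching of $G$. It crosses members of $\cB$ inside $T$ as $N_e$ does, and the others as $N$ does. So it conforms and equals $M$, which gives $e=m_T$.

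(c) Take any perfect matching of $K_T$. For each of its edges $e$, joining children $S$ and $S'$, match $S\cup S'$ by $N_e\cap E(S\cup S')$. Use $M$ on all remaining vertices. The result is a perfect matching of $G$. It crosses each member of $\cB$ as $M$ or one of the $N_e$ does, so it conforms and equals $M$.
\end{proof}

\subsection{A decomposition tree}

Kotzig's theorem~\cite{Kot59} states that if a nonempty graph has a unique perfect matching, then some edge of that matching is a bridge. Parallel edges do not affect this statement. Following the sequential algorithm of~\cite{GKT01}, we remove such bridges repeatedly, and so refine $\cB$ to a tree with root $T_0$.

The members of $\cB$ are the \emph{odd nodes}. A non-singleton $T\in\cB$ has two \emph{successors}: its base child, and the union of its other children. The latter is an \emph{even node of $T$}.

Every even node $U$ of $T$ is a union of pairs of children matched by $M$. By Lemma~\ref{lem:conform}(c), the subgraph of $K_T$ induced on $U$ has a unique perfect matching. So one of its matching edges is a bridge, joining children $S$ and $S'$, say. Split $U\setminus(S\cup S')$ into $U_1$ and $U_2$ so that this bridge is the only edge of $E^*$ between $S\cup U_1$ and $S'\cup U_2$. The successors of $U$ are $S$, $S'$ and the nonempty sets among $U_1,U_2$. The last two are again even nodes of $T$.

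The nodes form a laminar family. Each has at most four successors, and $M$ crosses no even node.

\begin{lemma}\label{lem:cross}
Let $U$ be an even node of $T$. Let $R\subseteq E^*$ cross $T$ exactly once, and cross each child of $T$ outside $U$ exactly once. Then $R$ crosses $U$ at most twice. If $m_T\in R$, it does not cross $U$.
\end{lemma}

\begin{proof}
Contract $U$, the set $Z=V\setminus T$, and each child of $T$ outside $U$. Keep the edges of $M\triangle R$ between different contracted sets. Each of these children has degree $0$, or has one edge from $M$ and one from $R$. The degree of $Z$ is $0$ if $m_T\in R$, and $2$ otherwise. The degree of $U$ is $|R\cap\delta(U)|$. Each edge at $U$ starts a path that ends at $U$ or at $Z$. It suffices to show that no such path returns to $U$.

Suppose one does. It avoids the base child, whose edge in $M$ leads to $Z$. So it is a trail in $K_T$ with both ends in $U$, and each interior node has its edge of $M$ on the trail. Let $W$ be the smallest even node of $T$ that contains $U$ and the trail. Then $W\ne U$, so $U$ lies in an even successor of $W$, say $W_1$.

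By minimality, the trail leaves $W_1$. Inside $W$ it can do so only by entering the end $S$ of the bridge of $W$. It therefore uses the bridge, and does so exactly once. This is impossible, since both of its ends lie on the same side of the bridge.
\end{proof}

\subsection{Pieces of an optimal path}

Fix $N\in F$ containing $g$. Then $M\triangle N$ is a single cycle through $g$, since any other cycle in it would have positive cost and could be dropped. A node is \emph{active} if it meets this cycle. The matching $N$ crosses each odd node once, and by Lemma~\ref{lem:cross} it crosses each even node at most twice. It crosses an active even node exactly twice, because the cycle must leave the node to reach $a$.

A \emph{piece} is a set $D=U\setminus U'$, where $U$ is an active node and the \emph{hole} $U'$ is empty or an active proper descendant of $U$. We regard $U$ and $U'$ as part of the data of the piece. Put
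\[
N_D=(N\cap E(D))\ \cup\ (M\cap E(U'))\ \cup\ (M\cap E(V\setminus U)).
\]
This is a matching of $G$. Let $Y(D)$ be the set of vertices it leaves uncovered. Each such vertex is an end of an edge of $M$ or $N$ that crosses $U$ or $U'$. Each of the two sets accounts for at most two uncovered vertices, so $|Y(D)|\le4$.

\begin{lemma}\label{lem:confine}
Let $D=U\setminus U'$ be a piece and let $Y=Y(D)$. Then $N_D$ is an optimal $Y$-matching. For every optimal $Y$-matching $N'$, the patch of $N'$ lies in $E(D)$, and $N'\cap E(D)$ covers the same vertices and has the same cost as $N\cap E(D)$.
\end{lemma}

\begin{proof}
Suppose that $B\in\cB$ is crossed by an edge of $N\cap E(D)$. Then $B$ meets $D$ but does not contain it. By laminarity, $B\subsetneq U$, and $B$ contains $U'$ or is disjoint from it. So no edge inside $U'$ or outside $U$ crosses $B$. Since $M$ and $N$ each cross $B$ only once, it follows that $N_D$ conforms. By Lemma~\ref{lem:conform}(a), $N_D$ is optimal and $N'$ conforms.

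We claim that $N'$ crosses neither $U$ nor $U'$. The matching $N_D$ crosses neither, so for odd nodes the claim follows from Lemma~\ref{lem:conform}(a).

Suppose that $U$ is an even node of $T$. Then $Y\subseteq U$, so $m_T\in N'$ by Lemma~\ref{lem:conform}(b). Each child of $T$ outside $U$ is odd and disjoint from $Y$, so $N'$ crosses it exactly once. By Lemma~\ref{lem:cross}, $N'$ does not cross $U$.

Suppose that $U'$ is an even node of $T'$. Put
\[
R_0=N\setminus(E(D)\cup E(U'))\qquad\text{and}\qquad R=R_0\cup(N'\cap E(U)).
\]
The union is disjoint, because an edge of $R_0$ inside $U$ has an end in $Y$. We show that $R$ crosses every $B\in\cB$ with $B\not\subseteq U'$ exactly once.
\begin{itemize}
\item If $B$ contains $U$ or is disjoint from it, then $R$ and $N$ cross $B$ in the same edges.
\item If $B\subsetneq U$, then $N'\cap E(U)$ crosses $B$ as often as $N'$ does, since $N'$ does not cross $U$. This is as often as $N_D$ does. Edges inside $U'$ do not cross $B$, so it is also as often as $N\cap E(D)$ does. Adding $R_0$ gives the count for $N$, which is one.
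\end{itemize}
By Lemma~\ref{lem:cross}, $R$ crosses $U'$ at most twice. As $U'$ is active, $R_0$ already crosses it twice. So $N'$ does not cross $U'$, which proves the claim.

Thus both $N'$ and $N_D$ split into perfect matchings of $U'\setminus Y$, of $D\setminus Y$ and of $(V\setminus U)\setminus Y$. Both are optimal, so corresponding parts have equal cost. The first and third parts of $N_D$ have cost zero, and the lemma follows.
\end{proof}

Call a piece $D$ \emph{solved} when $A_{Y(D)}$ is the patch of an optimal $Y(D)$-matching. A solved piece stays solved.

Let $D=U\setminus U'$ be a piece, and let $W$ be a non-singleton active node with $U'\subsetneq W\subseteq U$. The \emph{parts of $D$ at $W$} are the nonempty sets among $U\setminus W$ and the sets $W'\setminus U'$, where $W'$ ranges over the successors of $W$. Each part is either a piece or an inactive node.

\begin{lemma}\label{lem:combine}
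If all pieces among the parts of $D$ at $W$ are solved, then $D$ is solved after one more round.
\end{lemma}

\begin{proof}
For each of these at most five pieces $D_i$, let $N_i$ be the optimal $Y(D_i)$-matching stored in the table. In $N_D$, replace $N\cap E(D_i)$ by $N_i\cap E(D_i)$. By Lemma~\ref{lem:confine}, the result is a $Y(D)$-matching of the same cost, so it is optimal.

Inside an inactive node, $N$ agrees with $M$. So the patch of the result consists of the stored patches and some edges of $N$ between different parts. Each such edge crosses a successor of $W$, so there are at most eight. The patch is therefore a union of at most $13$ sets of the kind used by the algorithm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:path}]
We use the balanced splitting familiar from parallel tree contraction~\cite{MR85}. Pieces of size $1$ have an empty optimal patch, so they are solved in the first round. Suppose that all pieces of size at most $s\ge1$ are solved, and let $D=U\setminus U'$ be a piece with $s<|D|\le2s$.

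If $U'=\emptyset$, let $W\subseteq U$ be a minimal active node with $|W|>s$. Then $U\setminus W$ and all active successors of $W$ have size at most $s$. By Lemma~\ref{lem:combine}, $D$ is solved after one more round.

If $U'\ne\emptyset$, let $W$ be the smallest node that contains $U'$ and has $|W\setminus U'|>s$. It is active and lies in $U$. The part $U\setminus W$ and the part coming from the successor that contains $U'$ have size at most $s$. The other active parts have no hole and have size at most $2s$, so they are solved after one more round. Hence $D$ is solved after two.

After $2k+1$ rounds, all pieces are solved. In particular the piece $T_0$ is solved, and $Y(T_0)=\{a,b\}$.
\end{proof}

\end{document}
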